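# ℵ_ω can be a Jónsson cardinal

Claude

*Autonomous unpublished manuscript*

**Abstract.** If there is an extendible cardinal, then there is a forcing extension satisfying ZFC in which $\aleph_\omega$ is a Rowbottom cardinal, and hence a Jónsson cardinal. In another forcing extension, $\aleph_\omega$ is a Magidor cardinal. Both statements are consistent with GCH.

## 1. Introduction

A cardinal $\lambda$ is *Jónsson* if every $c:[\lambda]^{<\omega}\to\lambda$ omits a colour on $[A]^{<\omega}$ for some $A\in[\lambda]^\lambda$. A cardinal $\lambda>\aleph_1$ is *Rowbottom* if, for every $\rho<\lambda$, every $c:[\lambda]^{<\omega}\to\rho$ takes only countably many values on $[A]^{<\omega}$ for some $A\in[\lambda]^\lambda$. *Magidor* cardinals are defined like Jónsson cardinals, with bounded subsets of size $\aleph_0$ in place of finite subsets [GH].

No $\aleph_n$ is Jónsson [ErH], so $\aleph_\omega$ is the first candidate. Whether it can be Jónsson has been open since the 1960s; see [Ka, §8], [Es] and [EH24, §8].

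### Previous results

- Prikry [Pr] showed that a limit of $\omega$ measurable cardinals is Rowbottom, and that a measurable cardinal remains Rowbottom after Prikry forcing. These cardinals are limits of inaccessibles.
- Without choice, $\aleph_\omega$ is Rowbottom under AD, by Kleinberg [Kl]. With choice, "$\aleph_\omega$ is Jónsson" has been derived from generic large cardinal hypotheses that are not known to be consistent [Di].
- Finite fragments of the Rowbottom property are known to be consistent with ZFC. Foreman [Fo] obtained $(\aleph_3,\aleph_1)\twoheadrightarrow(\aleph_2,\aleph_0)$. For each given finite $m\ge2$, Eskew and Hayut [EH18, §3] forced $(\rho^{+2m},\rho^{+(m+1)})\twoheadrightarrow(\rho^{+m},\rho^+)$ for some $\rho$.
- Shelah [Sh] proved it consistent that every algebra on $\aleph_\omega$ has an infinite free subset.
- Garti and Hayut [GH] obtained Magidor cardinals from the rank-into-rank axioms I1 and I2.

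### New results

Write $[A]^{<\chi}_{\rm bd}$ and $[A]^{\le\chi}_{\rm bd}$ for the families of bounded subsets of $A$ of the indicated sizes.

**Theorem 1.** *Suppose there is an extendible cardinal, and let $\chi$ be $\aleph_0$ or $\aleph_1$. There is a set-generic extension in which GCH holds below $\aleph_\omega$ and the following is true. For every $\rho<\aleph_\omega$ and every $c:[\aleph_\omega]^{<\chi}_{\rm bd}\to\rho$, there is $A\subseteq\aleph_\omega$ of size $\aleph_\omega$ such that $c$ takes at most $\chi$ values on $[A]^{<\chi}_{\rm bd}$.*

**Corollary 2.** *If ZFC with an extendible cardinal is consistent, then so are:*

1. *ZFC + GCH + "$\aleph_\omega$ is Rowbottom, and hence Jónsson";*
2. *ZFC + GCH + "$\aleph_\omega$ is Magidor".*

There are no Jónsson cardinals in $L$. So, relative to an extendible cardinal, "$\aleph_\omega$ is Jónsson" is independent of ZFC + GCH. Part 2 answers Questions 3.1 and 3.2 of [GH], which ask whether $\aleph_\omega$ can be Magidor and whether a Magidor cardinal can fail to be a limit of weakly inaccessible cardinals. It also answers the ZF version of the first question [BG, Question 2.7], and it lowers the consistency upper bound for a Magidor cardinal to one extendible cardinal. We do not claim that this hypothesis is optimal.

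Theorem 1 follows from the next theorem by one collapse.

**Theorem 3.** *Let $\nu$ be extendible. There is a set-generic extension in which $\nu$ is inaccessible and, for $\lambda=\nu^{+\omega}$:*

1. *GCH holds in the interval $[\nu,\lambda)$;*
2. *for every $\rho<\lambda$ and $c:[\lambda]^{\le\nu}_{\rm bd}\to\rho$, there is $A\in[\lambda]^\lambda$ such that $c$ takes at most $\nu^+$ values on $[A]^{\le\nu}_{\rm bd}$.*

### Method and credits

Our starting point is the characterization of Magidor cardinals by Garti, Hayut and Shelah [GHS, Theorem 2.2]. Their witness is an elementary submodel assembled from $\omega$ countably closed pieces. A counterexample colouring can be taken inside the submodel, and closure then traps its values there. We use this mechanism in §2 to produce one piece at a time. Our pieces have smaller cardinality than the intervals they occupy, and they depend on the colouring. This avoids the obstructions in [GHS, Claim 2.4 and Theorem 3.4] and [Tr].

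A single step of our construction is a variant of the Eskew–Hayut theorem quoted above. In §§3–4 we arrange that the step can be repeated after all the earlier collapses. For this we use Laver's preparation [La] and the resurrection of extendibility embeddings, in the spirit of [Ts] and [Fu]. The result is a tree of finite iterations, with many choices for each next step.

The main new ingredient is Lemma 9, which makes infinitely many pieces cooperate. In §6 a diagonal Prikry sequence selects a branch of the tree, and we force along that branch. Combining Prikry forcing with collapses to reach $\aleph_\omega$ goes back to Magidor [Ma].

### Conventions

Stronger conditions are smaller. A forcing is *$\mu$-closed* if descending sequences of length less than $\mu$ have lower bounds; *$\mu$-directed closed* is defined similarly. "GCH in $[\mu,\mu')$" means that $2^\xi=\xi^+$ for all cardinals $\xi$ in that interval.

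Iterations use full sets of names. Names forced to be equal are identified and represented with least rank. Thus $P*\dot Q\in V_\kappa$ whenever $\kappa$ is inaccessible and $P,\dot Q\in V_\kappa$. We use the standard facts on factoring iterations, closure of their tails, and lifting embeddings from [Cu].

The relation $\mu\to[\theta]^{\le\nu}_{\rho,\tau}$ means that every $c:[\mu]^{\le\nu}\to\rho$ takes at most $\tau$ values on $[A]^{\le\nu}$ for some $A\in[\mu]^\theta$.

A cardinal $\nu$ is *extendible* if for every $\eta>\nu$ there is an elementary $e:V_\eta\to V_\zeta$ with critical point $\nu$ and $e(\nu)>\eta$. We use these standard facts [Ka, §§22–23]:

- An extendible cardinal is supercompact and has a proper class of inaccessibles above it.
- If $\kappa$ is supercompact, then $V_\kappa\prec_{\Sigma_2}V$.

We also use the Lévy–Solovay theorem that forcing of size less than $\kappa$ preserves $2^\kappa$-supercompactness of $\kappa$.

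## 2. One step

**Lemma 4.** *In a model $M$ of ZFC, let $\nu<\eta$ be inaccessible, let $\theta=\nu^{+m}$ with $1\le m<\omega$, and suppose GCH holds in $[\nu,\theta)$. Let $W$ be an extension of $M$ by $\theta^+$-closed forcing. Suppose $W$ contains an elementary embedding*
$$e:M_\eta\to W_\zeta$$
*of rank initial segments, with critical point $\nu$. Put $\delta=e(\nu)$ and $C=\mathrm{Col}(\theta^+,{<}\delta)^W$.*

*Then $C$ forces over $W$ that $\delta=\theta^{++}$, that GCH holds in $[\nu,\nu^{+(2m+2)})$, and that*
$$\nu^{+(2m+2)}\to[\theta]^{\le\nu}_{\theta^{++},\,\nu^+}.$$

*Proof.* The models $M$ and $W$ have the same $\theta$-sequences of elements of $M$. So they have the same cardinals up to $\theta^+$, and $W$ satisfies GCH in $[\nu,\theta)$. By elementarity, $W_\zeta$ satisfies ZFC, $\delta$ is inaccessible in $W$, $e(\theta)=(\delta^{+m})^W$, and $W$ satisfies GCH in $[\delta,e(\theta))$.

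The forcing $C$ is $\theta^+$-closed, $\delta$-c.c. and of size $\delta$. It forces $2^\theta=\theta^+$ and $2^{\theta^+}=\delta=\theta^{++}$, and it preserves the instances of GCH just listed. In the extension, $e(\theta)=\nu^{+(2m+2)}$. It remains to prove the partition relation.

Work in $W$, and let
$$X=\{e(f)(\nu): f\in M_\eta\text{ is a function with domain }\nu\}.$$
Then $X$ contains $\nu$ and the range of $e$. It has three further properties.

(i) *$X\prec W_\zeta$.* Suppose $W_\zeta\models\exists y\,\varphi(y,e(f)(\nu))$. In $M$, choose $h$ with domain $\nu$ such that $M_\eta\models\varphi(h(\alpha),f(\alpha))$ whenever a witness exists. Then $e(h)(\nu)\in X$ is a witness in $W_\zeta$. Apply the Tarski–Vaught test.

(ii) *Every subset of $X$ of size at most $\nu$ belongs to $X$.* Given $\langle e(f_\xi)(\nu):\xi<\nu\rangle$, the sequence $\langle f_\xi:\xi<\nu\rangle$ lies in $M$, and hence in $M_\eta$. Put $h(\alpha)=\{f_\xi(\alpha):\xi<\alpha\}$. Then $e(h)(\nu)=\{e(f_\xi)(\nu):\xi<\nu\}$.

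(iii) *$|X\cap W_{\delta+1}|\le\nu^+$.* Each member of this set is represented by a function from $\nu$ to $M_{\nu+1}$. In $M$ there are $2^\nu=\nu^+$ such functions.

Suppose some $p\in C$ forces that $\dot c:[e(\theta)]^{\le\nu}\to\delta$ is a counterexample. We may take $\dot c\in W_\zeta$. This assertion about $p$ and $\dot c$ is absolute between $W$ and $W_\zeta$, and its other parameters are definable from $\nu,\delta\in X$. By (i), we may therefore take $p,\dot c\in X$.

By (iii), at most $\nu^+$ dense subsets of $C$ belong to $X$. Build a descending sequence $\langle p_\xi:\xi<\nu^+\rangle$ in $C\cap X$, starting with $p$, that meets all of them. At successor steps use (i). At limit steps take the union, which belongs to $X$ by (ii). Since $\nu^+\le\theta$, the union $q$ of the whole sequence is a condition.

Let $A=e[\theta]$. This is a subset of $X\cap e(\theta)$ of size $\theta$. If $x\in[A]^{\le\nu}$, then $x\in X$ by (ii). Hence some $p_\xi$ decides $\dot c(x)$, and the value decided belongs to $X$. Since $C$ adds no new such sets $x$, the condition $q$ forces that all values of $\dot c$ on $[A]^{\le\nu}$ lie in $X\cap\delta$. By (iii), this contradicts $q\le p$. ∎

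## 3. A supply of embeddings

Let $\nu$ be extendible. The next lemma gives a Laver function for extendibility. Such functions are due to Corazza [Co]; we include a proof of the form we need.

**Lemma 5.** *There is $\ell:\nu\to V_\nu$ such that, for every limit ordinal $\eta>\nu$ and every $x\in V_\eta$, there is an elementary $e:V_\eta\to V_\zeta$ with critical point $\nu$, $e(\nu)>\eta$ and $e(\ell)(\nu)=x$.*

*Proof.* Let $\alpha$ be inaccessible and $u:\alpha\to V_\alpha$. Say that $u$ *misses* $(\eta,x)$ if $\eta>\alpha$ is a limit ordinal, $x\in V_\eta$, and there is no elementary $e:V_\eta\to V_\zeta$ with critical point $\alpha$, $e(\alpha)>\eta$ and $e(u)(\alpha)=x$.

Define $\ell$ recursively. Suppose $\alpha<\nu$ is inaccessible, $\ell[\alpha]\subseteq V_\alpha$, and $V_\nu$ satisfies that $\ell\restriction\alpha$ misses some pair. Choose such a pair $(\eta,x)$ with $\eta$ least, and put $\ell(\alpha)=x$. In all other cases put $\ell(\alpha)=\emptyset$.

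Suppose $\ell$ misses a pair, and let $\eta_0$ be the least first coordinate of such a pair. Choose a limit $\beta>\eta_0$ so large that, for all limit $\eta\in(\nu,\eta_0]$ and $x\in V_\eta$, if $(\eta,x)$ is not missed then a witnessing embedding lies in $V_\beta$. Take an elementary $j:V_\beta\to V_{\beta'}$ with critical point $\nu$ and $j(\nu)>\beta$.

The models $V$ and $V_{j(\nu)}$ agree about which pairs with $\eta\le\eta_0$ are missed by $\ell=j(\ell)\restriction\nu$. By elementarity, $\ell$ therefore misses $(\eta_0,j(\ell)(\nu))$. But $j\restriction V_{\eta_0}$ witnesses that it does not. ∎

Fix such an $\ell$.

**Lemma 6.** *Let $\eta>\nu$ be inaccessible and $x\in V_\eta$. There is a $2^\kappa$-supercompact cardinal $\kappa>\eta$ with the following property. For every $\alpha<\kappa$, there is an elementary $e:V_\eta\to V_\zeta$ with critical point $\nu$ such that $e(\ell)(\nu)=x$ and $\alpha<e(\nu)<\zeta<\kappa$.*

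*Proof.* Let $\beta>\eta$ be inaccessible. By Lemma 5, take $j:V_\beta\to V_{\beta'}$ with critical point $\nu$, $j(\ell)(\nu)=x$ and $\kappa=j(\nu)>\beta$. Since $\nu$ is supercompact in $V_\beta$, the cardinal $\kappa$ is supercompact in $V_{\beta'}$, a model of ZFC. So $\kappa$ is $2^\kappa$-supercompact in $V$, and $V_\kappa\prec_{\Sigma_2}V_{\beta'}$.

Given $\alpha<\kappa$, consider the statement that there are $\zeta$ and an elementary $e:V_\eta\to V_\zeta$ with critical point $\nu$, $e(\ell)(\nu)=x$ and $e(\nu)>\alpha$. It is $\Sigma_2$, with parameters in $V_\kappa$. It holds in $V_{\beta'}$, as witnessed by $j\restriction V_\eta$. So it holds in $V_\kappa$. ∎

Let $\mathbb L$ be the Laver preparation defined from $\ell$. This is the Easton support iteration of length $\nu$ which forces with $\dot Q$ at stage $\xi$ when:

- $\xi$ is inaccessible and $\ell[\xi]\subseteq V_\xi$; and
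- $\ell(\xi)=(\dot Q,\gamma)$, where $\gamma$ is an ordinal and $\dot Q$ is an $\mathbb L_\xi$-name for a $\xi$-directed closed poset.

All other stages are trivial. This forcing preserves the inaccessibility of $\nu$.

**From now on, $\bar V$ denotes the original universe, and $V=\bar V[K]$, where $K$ is $\mathbb L$-generic.**

**Proposition 7.** *In $V$, let $\gamma>\nu$ be inaccessible and let $P\in V_\gamma$ be $\nu$-directed closed. There are an inaccessible $\eta>\gamma$ and a $2^\kappa$-supercompact $\kappa>\eta$ with the following property.*

*For every $\alpha<\kappa$, there are ordinals $\alpha<\delta<\zeta<\kappa$ and a $P$-name $\dot R\in V_\kappa$ for a $\gamma$-directed closed poset such that, whenever $G*H$ is $P*\dot R$-generic, $V[G*H]$ contains an elementary embedding*
$$e:V[G]_\eta\to V[G*H]_\zeta$$
*with critical point $\nu$ and $e(\nu)=\delta$.*

*Proof.* Choose an $\mathbb L$-name $\dot P\in\bar V_\gamma$ for $P$ which is forced to be $\nu$-directed closed. Let $\eta>\gamma$ be inaccessible. Apply Lemma 6 in $\bar V$ to $x=(\dot P,\gamma)$, obtaining $\kappa$. By Lévy–Solovay, $\kappa$ is $2^\kappa$-supercompact in $V$.

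Given $\alpha<\kappa$, take $e:\bar V_\eta\to\bar V_\zeta$ as in Lemma 6 with $\delta=e(\nu)>\max(\alpha,\eta)$. The iteration $e(\mathbb L)$ agrees with $\mathbb L$ below $\nu$ and uses $\dot P$ at $\nu$. It is trivial at every stage $\xi\in(\nu,\gamma]$, because $e(\ell)(\nu)\notin\bar V_\xi$. Hence
$$e(\mathbb L)\simeq\mathbb L*\dot P*\dot T,$$
where $\dot T$ is forced to be $\gamma$-directed closed.

Let $G*H_0$ be $P*\dot T$-generic over $V$. Conditions in $\mathbb L$ have bounded support, so $e$ lifts in $V[G*H_0]$ to
$$e:V_\eta\to V[G*H_0]_\zeta.$$
The set $e[G]$ belongs to $V[G*H_0]$ and is a directed subset of $e(P)$ of size less than $\delta$. Since $e(P)$ is $\delta$-directed closed, $e[G]$ has a lower bound. Force with $e(P)$ below such a bound, obtaining $H_1$. Then $e$ lifts again to
$$e:V[G]_\eta\to V[G*H_0*H_1]_\zeta.$$

Let $\dot R$ name the two-step forcing that adds $H_0*H_1$. It is $\gamma$-directed closed. Since $\zeta<\kappa$, the name can be taken in $V_\kappa$. ∎

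## 4. A tree of finite iterations

Put $m_0=1$ and $m_{n+1}=2m_n+2$. We write
$$\theta_n=\nu^{+m_n},$$
**evaluated in the model under discussion**. In a forcing statement, $\theta_n$ is thus a term evaluated in the extension.

Given cardinals $\kappa_0,\dots,\kappa_{n-1}$, let $S_n=\prod_{k<n}\kappa_k$. In particular, $S_0=\{\emptyset\}$.

**Proposition 8.** *In $V$ there are inaccessible cardinals $\nu<\kappa_{-1}<\kappa_0<\kappa_1<\cdots$, posets $P_s$, and $P_s$-names $\dot Q_{s^\frown\alpha}\in V_{\kappa_n}$, for $n<\omega$, $s\in S_n$ and $\alpha<\kappa_n$, such that*
$$P_{s^\frown\alpha}=P_s*\dot Q_{s^\frown\alpha}$$
*and the following hold.*

- **(T1)** *$\kappa_n$ is $2^{\kappa_n}$-supercompact, and $P_s\in V_{\kappa_{n-1}}$ is $\nu$-directed closed.*
- **(T2)** *$P_s$ forces that GCH holds in $[\nu,\theta_n)$ and that $\dot Q_{s^\frown\alpha}$ is $\theta_n^+$-directed closed.*
- **(T3)** *$P_{s^\frown\alpha}$ forces that $\kappa_{n-1}$ and $(2^{|\alpha|})^V$ have cardinality at most $\theta_n^+$.*
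- **(T4)** *$P_{s^\frown\alpha}$ forces $2^{\theta_n^+}=\theta_n^{++}$ and $\theta_{n+1}\to[\theta_n]^{\le\nu}_{\theta_n^{++},\,\nu^+}$.*

*Proof.* Let $\kappa_{-1}>\nu$ be inaccessible. Let $P_\emptyset=\mathrm{Add}(\nu^+,1)$, which forces $2^\nu=\nu^+$.

Suppose the $P_s$ have been defined for $s\in S_n$. Let $P$ be their lottery sum, that is, their disjoint union with a new greatest element. This is $\nu$-directed closed. Choose an inaccessible $\gamma>\kappa_{n-1}$ with $P\in V_\gamma$, and let $\eta$ and $\kappa_n=\kappa$ be given by Proposition 7.

For each $\alpha<\kappa_n$, take $\delta,\zeta,\dot R$ from that proposition with $\delta>\max(\alpha,\gamma)$. A generic for $P_s$ amounts to a generic for $P$ that chooses the summand $s$. So we may regard $\dot R$ as a $P_s$-name. Let $\dot Q_{s^\frown\alpha}\in V_{\kappa_n}$ name
$$R*\dot{\mathrm{Col}}(\theta_n^+,{<}\delta).$$

In an extension by $P_s$, the cardinals $\nu$ and $\eta$ are inaccessible and $\theta_n^+<\gamma$. Thus this iterand is $\theta_n^+$-directed closed, and Lemma 4 applies with $m=m_n$. It gives (T4) and GCH in $[\nu,\theta_{n+1})$. It also gives (T3), since $\delta$ is an inaccessible above $\alpha$ and $\kappa_{n-1}$ which becomes $\theta_n^{++}$. ∎

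For each $n$, fix an ultrapower embedding $i_n:V\to N_n$ with critical point $\kappa_n$, where $N_n$ is closed under $2^{\kappa_n}$-sequences. Let
$$U_n=\{Z\subseteq\kappa_n:\kappa_n\in i_n(Z)\}.$$

## 5. Making the steps cooperate

Finitely many instances of (T4) can be applied to a colouring one after another, from the top down. With infinitely many there is no top, and the colouring to be handled at level $n$ depends on the choices at all higher levels. We resolve this in $N_n$. There, one set handles all colourings represented by sequences from $V$, so it can be chosen before we know which of them will be needed.

Fix $1\le r<\omega$ and an ordinal $\rho<\kappa_{r-1}$. Throughout this section, $n\ge r$. Let $\mathcal H_n$ denote the set of all functions
$$h:[\theta_n]^{\le\nu}\to[\rho]^{\le\nu^+},$$
again evaluated in the model under discussion.

For $s\in S_n$, let $E_s$ be the set of $P_s$-names in $V_{\kappa_{n-1}}$ that are forced to belong to $\mathcal H_n$. By (T1), every $P_s$-name for a member of $\mathcal H_n$ is equivalent to one in $E_s$.

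In an extension by $P_s$ we have $2^\nu=\nu^+$, so $\theta_n^\nu=\theta_n$ by Hausdorff's formula. Each member of $\mathcal H_n$ is therefore coded by a $\theta_n$-sequence of ordinals. Consequently:

$(*)$ Further $\theta_n^+$-closed forcing changes none of $\theta_n$, $[\theta_n]^{\le\nu}$ and $\mathcal H_n$.

For $h\in\mathcal H_n$, $f\in\mathcal H_{n+1}$ and $A\subseteq\theta_{n+1}\setminus\theta_n$, say that **$h$ covers $f$ on $A$** if
$$f(x\cup a)\subseteq h(x)\qquad\text{for all }x\in[\theta_n]^{\le\nu}\text{ and }a\in[A]^{\le\nu}.$$

**Lemma 9.** *Work in $V$. Suppose that for all $n\ge r$ and $s\in S_n$ we are given a name $\dot h^0_s\in E_s$ and, for each $\alpha<\kappa_n$, a $P_s$-name $\dot p_{s^\frown\alpha}$ for a condition in $\dot Q_{s^\frown\alpha}$.*

*Then there are names $\dot h^k_s\in E_s$ for $1\le k<\omega$, and sets $Z_s\in U_n$, with the following property. For all $n\ge r$, $s\in S_n$ and $\alpha\in Z_s$, there is a $P_s$-name $\dot q_{s^\frown\alpha}$ for an extension of $\dot p_{s^\frown\alpha}$ such that $(1,\dot q_{s^\frown\alpha})$ forces in $P_{s^\frown\alpha}$:*

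$(\dagger)$ *There is $A\subseteq\theta_{n+1}\setminus\theta_n$ of size $\theta_n$ such that, for every $k<\omega$, $\dot h^{k+1}_s$ covers $\dot h^k_{s^\frown\alpha}$ on $A$.*

*Proof.* **Step 1: one set for all sequences of names.** Fix $n\ge r$ and $s\in S_n$. For a sequence $y=\langle y_\alpha:\alpha<\kappa_n\rangle$, write $y^*=i_n(y)(\kappa_n)$. Put
$$\dot Q^*_s=\langle\dot Q_{s^\frown\alpha}:\alpha<\kappa_n\rangle^*,\qquad
\dot p^*_s=\langle\dot p_{s^\frown\alpha}:\alpha<\kappa_n\rangle^*.$$
The embedding $i_n$ fixes $P_s$, $\nu$, $\rho$ and $\kappa_{n-1}$. By elementarity, (T2)–(T4) hold in $N_n$ for $P_s*\dot Q^*_s$, with $\kappa_n$ in the role of $\alpha$.

Let
$$F_s=\prod_{\alpha<\kappa_n}E_{s^\frown\alpha}.$$
Its members are functions from $\kappa_n$ to $V_{\kappa_n}$. By the closure of $N_n$, both $F_s$ and the map $f\mapsto f^*$ on $F_s$ belong to $N_n$. Moreover, $N_n\models|F_s|\le2^{\kappa_n}$. In $N_n$, each $f^*$ is a $P_s*\dot Q^*_s$-name for a member of $\mathcal H_{n+1}$.

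Work in an extension of $N_n$ by $P_s*\dot Q^*_s$, and write $f^*$ also for the interpretation of that name. For $a\in[\theta_{n+1}\setminus\theta_n]^{\le\nu}$, define
$$u(a)=\{(f,x,\xi)\in F_s\times[\theta_n]^{\le\nu}\times\rho:\ \xi\in f^*(x\cup a)\}.$$
By (T3), the set $F_s\times[\theta_n]^{\le\nu}\times\rho$ has size at most $\theta_n^+$. So $u$ has at most $2^{\theta_n^+}=\theta_n^{++}$ values. Since $|\theta_{n+1}\setminus\theta_n|=\theta_{n+1}$, (T4) gives $A\subseteq\theta_{n+1}\setminus\theta_n$ of size $\theta_n$ such that $u$ takes at most $\nu^+$ values on $[A]^{\le\nu}$.

For $f\in F_s$ and $x\in[\theta_n]^{\le\nu}$, put
$$(\partial f)(x)=\bigcup\{f^*(x\cup a):a\in[A]^{\le\nu}\}.$$
For fixed $f$ and $x$, the set $f^*(x\cup a)$ is determined by $u(a)$. So this is a union of at most $\nu^+$ sets, each of size at most $\nu^+$. Hence $\partial f\in\mathcal H_n$, and $\partial f$ covers $f^*$ on $A$.

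By the maximal principle in $N_n$, fix a name $\dot A_s$ for such a set $A$. This determines names for all the $\partial f$. Make these choices for every $n\ge r$ and $s\in S_n$.

**Step 2: recursion over the whole tree.** By recursion on $k$, simultaneously for all $n\ge r$ and $s\in S_n$, we define $\dot h^k_s\in E_s$ and $P_s$-names $\dot b^k_s\in N_n$ for conditions in $\dot Q^*_s$. The names $\dot h^0_s$ are given. Put $\dot b^0_s=\dot p^*_s$.

Suppose stage $k$ is complete at all nodes. For $s\in S_n$, let
$$f^k_s=\langle\dot h^k_{s^\frown\alpha}:\alpha<\kappa_n\rangle\in F_s.$$
By $(*)$ in $N_n$, the forcing $\dot Q^*_s$ adds no members of $\mathcal H_n$. So, in any extension of $N_n$ by $P_s$, some extension of $b^k_s$ decides the whole function $\partial f^k_s$. The maximal principle gives $P_s$-names $\dot b^{k+1}_s$ and $\dot h^{k+1}_s$ such that, in $N_n$,
$$\Vdash_{P_s}\dot b^{k+1}_s\le\dot b^k_s
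\qquad\text{and}\qquad
(1,\dot b^{k+1}_s)\Vdash\partial f^k_s=\dot h^{k+1}_s.$$
The set $E_s$ is the same in $V$ and $N_n$, so we may take $\dot h^{k+1}_s\in E_s$. This completes stage $k+1$.

**Step 3: reflection.** Fix $s\in S_n$. The sequence $\langle\dot b^k_s:k<\omega\rangle$ belongs to $N_n$. Since $\dot Q^*_s$ is forced to be countably closed, $N_n$ has a name $\dot b_s$ for a lower bound. It is forced to extend $\dot p^*_s$. In $N_n$, the condition $(1,\dot b_s)$ forces that, for every $k$, $\dot h^{k+1}_s$ covers $(f^k_s)^*$ on $\dot A_s$.

Let $Z_s$ be the set of $\alpha<\kappa_n$ for which a name $\dot q_{s^\frown\alpha}$ as in the statement exists. The sequence $\langle\dot h^{k+1}_s:k<\omega\rangle$ lies in $V_{\kappa_n}$, so it is fixed by $i_n$. Also,
$$i_n(\langle f^k_s:k<\omega\rangle)=\langle i_n(f^k_s):k<\omega\rangle.$$
Thus $\dot b_s$ witnesses that $\kappa_n\in i_n(Z_s)$. Hence $Z_s\in U_n$. ∎

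## 6. Proof of Theorem 3

### Choosing a branch

Let $\lambda=\sup_n\kappa_n$, and let $\mathbb D$ be diagonal Prikry forcing for $\langle U_n:n<\omega\rangle$. A condition is a pair $(s,\langle Y_k:k\ge n\rangle)$, where $s\in S_n$ and $Y_k\in U_k$. An extension lengthens the stem $s$ using points from the corresponding sets $Y_k$, and shrinks the remaining sets. An extension is *direct* if it keeps the stem.

We use two standard facts [Gi, §1.3]. Every statement of the forcing language is decided by a direct extension of any given condition, and $\mathbb D$ adds no bounded subsets of $\lambda$.

Let $g\in\prod_n\kappa_n$ be the generic sequence. Then $V[g]_\lambda=V_\lambda$.

**Lemma 10.**

(a) *If $\langle Z_s:n\ge r,\ s\in S_n\rangle\in V$ and each $Z_s\in U_{|s|}$, then $g(n)\in Z_{g\restriction n}$ for all sufficiently large $n$.*

(b) *If $\langle y_n:n\ge r\rangle\in V[g]$ and each $y_n\in V_{\kappa_{n-1}}$, then there is a function $\Phi\in V$ with $\Phi(g\restriction n)=y_n$ for all $n\ge r$.*

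*Proof.* (a) Since $|S_n|<\kappa_n$, we have $\bigcap_{s\in S_n}Z_s\in U_n$. Any condition can be shrunk into these sets.

(b) Let $d=(t,\langle Y_k:k\ge|t|\rangle)$, with $|t|\ge r$, force that $\dot y_n\in V_{\kappa_{n-1}}$ for all $n\ge r$. Let $s\in S_n$ be the stem of an extension of $d$. The direct extension order on conditions with stem $s$ is $\kappa_n$-closed, and $|V_{\kappa_{n-1}}|<\kappa_n$. So some direct extension $d_s$ of $(s,\langle Y_k:k\ge n\rangle)$ decides $\dot y_n$. Call the value $\Phi(s)$.

For each $k\ge|t|$, intersect the $k$-th measure one sets of all the $d_s$ with $|s|\le k$. There are fewer than $\kappa_k$ of these. The resulting direct extension of $d$ forces $\dot y_n=\Phi(\dot g\restriction n)$ for all $n\ge|t|$. By density, some $\Phi\in V$ works for all sufficiently large $n$. Now modify finitely many of its values. ∎

### Forcing along the branch

Work in $V[g]$. Put $P_n=P_{g\restriction n}$ and $\dot Q_n=\dot Q_{g\restriction(n+1)}$, so that $P_{n+1}=P_n*\dot Q_n$. Let $P_\omega$ be the full support limit of this iteration. For $p\in P_\omega$, write $p|n$ for its projection to $P_n$, and $p(n)$ for its coordinate in $\dot Q_n$.

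Let $G$ be $P_\omega$-generic over $V[g]$, with projections $G_n$. We show that $V[g][G]$ satisfies Theorem 3.

Since $V[g]_\lambda=V_\lambda$ and $P_n\in V_\lambda$, the models $V[G_n]$ and $V[g][G_n]$ have the same sets of rank less than $\lambda$. In particular, the closure statements in (T2) remain true over $V[g]$. The tail of $P_\omega$ after $P_n$ is a full support iteration of $\theta_n^+$-closed posets, so it is $\theta_n^+$-closed.

It follows that $\theta_n$, $\mathcal P(\theta_n)$ and $[\theta_n]^{\le\nu}$ are the same in $V[G_n]$ and $V[g][G]$. By (T1) and (T3),
$$\kappa_{n-1}<\theta_{n+1}<\kappa_n.$$
So in $V[g][G]$ we have $\lambda=\sup_n\theta_n=\nu^{+\omega}$, the cardinal $\nu$ is inaccessible, and GCH holds in $[\nu,\lambda)$. This proves clause 1.

### The partition property

Work again in $V[g]$. Let $0<\rho<\lambda$, and let $\dot c$ be a $P_\omega$-name for a function from $[\lambda]^{\le\nu}_{\rm bd}$ to $\rho$. Fix $r\ge1$ with $\rho<\kappa_{r-1}$, and use the notation of §5. Let $p^r\in P_\omega$ be arbitrary. We find an extension of $p^r$ that forces clause 2 for $\dot c$.

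**Reducing the name.** The tail after $P_n$ adds no $\theta_n$-sequences of ordinals. Hence, over the extension by $P_n$, every tail condition has an extension that decides $\dot c\restriction[\theta_n]^{\le\nu}$. Since the iteration has full support, a $P_n$-name for a tail condition can be converted, coordinate by coordinate, into the tail of a condition in $P_\omega$.

We can therefore choose, recursively for $n\ge r$, conditions $p^{n+1}\le p^n$ and names $\dot h_n\in E_{g\restriction n}$ such that $p^{n+1}|n=p^n|n$ and
$$p^{n+1}\Vdash\ \dot h_n(x)=\{\dot c(x)\}\ \text{ for all }x\in[\theta_n]^{\le\nu}.$$
Let $p$ be the condition with $p|n=p^n|n$ for all $n\ge r$. Then $p\le p^n$ for all $n\ge r$.

**Applying Lemma 9.** For $n\ge r$, the pair $(\dot h_n,p(n-1))$ lies in $V_{\kappa_{n-1}}$. By Lemma 10(b), there are families $\langle\dot h^0_s\rangle$ and $\langle\dot p_{s^\frown\alpha}\rangle$ in $V$ such that
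$$\dot h^0_{g\restriction n}=\dot h_n,\qquad \dot p_{g\restriction(n+1)}=p(n)\qquad(n\ge r).$$
In $V$, replace any missing value, or any value that is not a name of the required kind, by a default name. This changes nothing along $g$, and the families now satisfy the hypothesis of Lemma 9.

Apply that lemma in $V$, obtaining $\dot h^k_s$, $Z_s$ and $\dot q_{s^\frown\alpha}$. By Lemma 10(a), there is $n_0\ge r$ such that $g(n)\in Z_{g\restriction n}$ for all $n\ge n_0$. Define $q\le p$ by
$$q|n_0=p|n_0,\qquad q(n)=\dot q_{g\restriction(n+1)}\quad(n\ge n_0).$$

**The condition $q$ works.** Suppose $q\in G$. Let $c$ be the interpretation of $\dot c$, and let $h^k_n$ be the interpretation of $\dot h^k_{g\restriction n}$ by $G_n$.

For $n\ge n_0$, the filter $G_{n+1}$ is generic over $V$ and contains $(1,q(n))$. By $(\dagger)$, there is $A_n\subseteq\theta_{n+1}\setminus\theta_n$ of size $\theta_n$ such that $h^{k+1}_n$ covers $h^k_{n+1}$ on $A_n$ for every $k$. This remains true in $V[g][G]$, which has the same subsets of $\theta_{n+1}$ as $V[G_{n+1}]$.

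In $V[g][G]$, choose such sets $A_n$ and put
$$A=\bigcup_{n\ge n_0}A_n,\qquad B=\bigcup_{k<\omega}h^k_{n_0}(\emptyset).$$
Then $|A|=\lambda$ and $|B|\le\nu^+$.

Let $y\in[A]^{\le\nu}_{\rm bd}$, and choose $n>n_0$ with $y\subseteq\theta_n$. For $n_0\le j<n$, the part of $y$ in $[\theta_j,\theta_{j+1})$ is a subset of $A_j$. Also $y\cap\theta_{n_0}=\emptyset$. Applying the covering property repeatedly gives
$$\{c(y)\}=h^0_n(y)\subseteq h^1_{n-1}(y\cap\theta_{n-1})\subseteq\cdots\subseteq h^{\,n-n_0}_{n_0}(\emptyset)\subseteq B.$$
So $c$ takes at most $\nu^+$ values on $[A]^{\le\nu}_{\rm bd}$. Since $p^r$ was arbitrary, clause 2 is forced. This proves Theorem 3. ∎

## 7. Down to ℵ_ω

*Proof of Theorem 1.* Start in the model of Theorem 3, and force with $\mathrm{Col}(\chi,\nu^+)$. This forcing has size $\nu^+$ and adds no sets of ordinals of size less than $\chi$. It collapses $\nu^+$ to $\chi$ and preserves all larger cardinals. So $\lambda$ becomes $\aleph_\omega$.

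Counting nice names gives GCH in $[\chi,\aleph_\omega)$. If $\chi=\aleph_1$, then CH also holds, since no reals are added and the old continuum is collapsed to $\aleph_1$.

Let $\dot c$ name a function from $[\lambda]^{<\chi}_{\rm bd}$ to $\rho<\lambda$. In the model before the collapse, let $d(y)$ be the set of ordinals that some condition forces to be the value $\dot c(y)$. For the remaining $y\in[\lambda]^{\le\nu}_{\rm bd}$, put $d(y)=\emptyset$. Each $d(y)$ lies in $[\rho]^{\le\nu^+}$, and this set has size less than $\lambda$.

By Theorem 3, there is $A\in[\lambda]^\lambda$ such that $d$ takes at most $\nu^+$ values on $[A]^{\le\nu}_{\rm bd}$. The union of these values has size at most $\nu^+$. After the collapse it has size at most $\chi$, and it contains every value of $c$ on $[A]^{<\chi}_{\rm bd}$. ∎

*Proof of Corollary 2.* Over a model of Theorem 1, force GCH at and above $\aleph_\omega$ by the usual Easton support class iteration. This adds no $\aleph_\omega$-sequences of ordinals. The colourings in Theorem 1 have domain of size $\aleph_\omega$, so the conclusion of that theorem is preserved.

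For $\chi=\aleph_0$, that conclusion says exactly that $\aleph_\omega$ is Rowbottom. For either value of $\chi$, take a colouring with $\aleph_\omega$ colours and replace all values $\ge\chi^+$ by $0$. The conclusion of Theorem 1 then gives a set of size $\aleph_\omega$ on which the original colouring omits a colour below $\chi^+$. Thus $\aleph_\omega$ is Jónsson when $\chi=\aleph_0$, and Magidor when $\chi=\aleph_1$. ∎
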